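\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,enumerate,slashed}
\usepackage[margin=1in]{geometry}

\title{Sharp uniform decay for massive Dirac fields on Kerr--Newman black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\ang}[1]{\left\langle #1\right\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\xh}{x_{\mathrm{h}}}
\newcommand{\xs}{x^{\sharp}}
\newcommand{\zs}{z^{\sharp}}
\newcommand{\lp}{\lessapprox}
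\newcommand{\gp}{\gtrapprox}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccosh}{arccosh}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We determine the rate at which a massive Dirac field with compactly supported data decays, uniformly in space, outside a subextremal Kerr--Newman black hole whose gravity dominates its Coulomb force. The rate is $t^{-1/2}$ times an explicit subpolynomial factor, and generic data attain it. We deduce that the Minkowskian $L^{p}$ decay exponents persist exactly for $p\leq 3$, and that the sharp local decay exponent for Schwartz data is $1/2$. The same results hold for the Klein--Gordon equation on Schwarzschild and Reissner--Nordstr\"om black holes.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of the massive Dirac equation in the gravitational and Coulomb fields of a charged, rotating black hole. For smooth, compactly supported data we find the exact rate of decay, uniformly in space. No symmetry is assumed and all angular modes are present. On Minkowski space the corresponding rate is $t^{-3/2}$, and for one angular mode at a fixed radius outside a black hole it is $t^{-5/6}$. The uniform rate turns out to be much slower than either.

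Let $M$, $aM$ and $Q$ be the mass, angular momentum and charge of the black hole, with $a^{2}+Q^{2}<M^{2}$. We use Boyer--Lindquist coordinates and write $r_{+}$ for the larger root of $\Delta=r^{2}-2Mr+a^{2}+Q^{2}$. The field $\Psi$ has mass $m>0$ and charge $e$; its equation is written out in Section~\ref{sec:equation}. As in~\cite{FKSY02}, we assume throughout that $Z=eQ$ satisfies
\begin{equation}\label{eq:charge}
  |Z|<mM,
\end{equation}
which is automatic on Schwarzschild and Kerr. Fix $r_{+}<r_{0}<R$, and let $\cD_{R}$ be the Fr\'echet space of smooth data at $t=0$ supported in $r_{0}\leq r\leq R$. For $t\geq 16$ put
\[
  \ell(t)=\frac{\log t}{\log\log t},\qquad
  \cE_{\gamma}(t)=t^{-1/2}e^{\gamma\ell(t)},\qquad
  \gamma(R)=\frac14\int_{r_{+}}^{R}\frac{dr}{\sqrt\Delta}
  =\frac14\arccosh\frac{R-M}{r_{+}-M}.
\]
A property is called \emph{generic} if it holds on a residual set. Our main result is as follows.

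\begin{theorem}\label{thm:main}
For every $\gamma>\gamma(R)$ there are $C$ and $n$ so that the solution with data $\Psi_{0}\in\cD_{R}$ satisfies
\begin{equation}\label{eq:main}
  |\Psi|\leq C\,r^{-1}\,\cE_{\gamma}(t)\norm{\Psi_{0}}_{C^{n}}
  \qquad\text{for all } t\geq16,\ r\geq r_{0}.
\end{equation}
For generic $\Psi_{0}\in\cD_{R}$,
\begin{equation}\label{eq:limsup}
  \limsup_{t\to\infty}\frac{1}{\ell(t)}
  \log\Big(t^{1/2}\sup_{r\geq r_{0}}|\Psi(t)|\Big)=\gamma(R),
\end{equation}
and this remains true if the supremum is restricted to $r_{0}\leq r\leq(\log t)^{2}$.
\end{theorem}

Thus the uniform rate is $t^{-1/2+o(1)}$, and the $o(1)$ cannot be dropped. Where $r$ is comparable to $t$, the bound \eqref{eq:main} gives the Minkowskian exponent $3/2$. A version of it holds up to the horizon (Theorem~\ref{thm:upper}). It is strong enough to determine the decay exponent in every $L^{p}$ with $p\geq2$:

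\begin{theorem}\label{thm:Lp}
For $\Psi_{0}\in\cD_{R}$ and $2\leq p\leq\infty$,
\[
  \limsup_{t\to\infty}\frac{\log\norm{\Psi(t)}_{L^{p}(r\geq r_{0})}}{\log t}
  \leq-\min\Big(\frac32-\frac3p,\ \frac12\Big),
\]
with equality for generic $\Psi_{0}$.
\end{theorem}

The same rate governs \emph{local} decay once compact support is relaxed to rapid decay. Let $\cS$ be the space of Schwartz data supported in $r\geq r_{0}$.

\begin{theorem}\label{thm:schwartz}
For $\Psi_{0}\in\cS$,
\[
  \limsup_{t\to\infty}\frac{1}{\ell(t)}
  \log\Big(t^{1/2}\sup_{r_{0}\leq r\leq R}|\Psi(t)|\Big)\leq\gamma(R),
\]
with equality for generic $\Psi_{0}\in\cS$.
\end{theorem}

The mechanism is stable trapping. A wave with large angular momentum $L$ can orbit at $r\sim L^{2}$, behind a barrier whose transmission probability is $\epsilon=L^{-4L}e^{O(L)}$. Data in $\cD_{R}$ excite this wave with amplitude roughly $\epsilon^{1/2}e^{4\gamma(R)L}$, and it survives for a time $1/\epsilon$. The largest wave left at time $t$ has $\epsilon$ near $1/t$, so that $4L\sim\ell(t)$.

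Our starting point is the work of Baskin, Booth and Gell-Redman~\cite{BBG}. For the massless Dirac--Coulomb system on Minkowski space, they describe the decay jointly at null and timelike infinity and compute the exponents. For massless fields on black holes see, for example, \cite{MaZhang,Gajic}. With a mass, the flat Coulomb problem has bound states and solutions need not decay. If the point charge is a black hole, the bound states leak through the horizon and the question of global decay makes sense again.

Earlier work on decay rates for massive fields has concentrated on bounded regions. Koyama and Tomimatsu~\cite{KT} predicted the rate $t^{-5/6}$ at a fixed radius. Finster, Kamran, Smoller and Yau~\cite{FKSY02} obtained it for finitely many angular modes of the Dirac equation on Kerr--Newman. Pasqualotto, Shlapentokh-Rothman and Van de Moortel~\cite{PSV} found the precise tail of each mode of the Klein--Gordon equation on Reissner--Nordstr\"om; see~\cite{Gunara} for the Proca field.

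The closest work to ours is that of Shlapentokh-Rothman and Van de Moortel~\cite{SV}, who summed the Klein--Gordon modes and proved decay like $t^{-5/6+1/23}$ in bounded regions. The trapped waves at $r\sim L^{2}$, the size of $\epsilon$, and the resonant form of the Green's function all appear there. They note in~\cite[Remark 1.1]{SV} that their method gives some polynomial rate uniformly in $r$ for compactly supported data, and locally for polynomially decaying data. They give no exponents, and leave the uniform problem to future work. Theorem~\ref{thm:KG} below gives the sharp uniform rate in their setting, and the sharp local rate for Schwartz data.

\subsection{Notation}
Constants may depend on $M,a,Q,m,Z,r_{0},R$, and we use $\lesssim$ and $\asymp$ in the usual way. The separated equation has a large parameter $\Lambda\geq2$, which measures the time and angular frequencies together. We write
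\[
  A\lp B\ \text{ if }\ A\leq\Lambda^{C}B,\qquad
  A\approx B\ \text{ if }\ A\lp B\lp A.
\]
Such losses cost only derivatives of the data. We set $D=-i\partial$ and $\hat f(\omega)=\int e^{i\omega t}f\,dt$.

\subsection{Outline of proof}

\subsubsection*{One barrier}
After separation of variables we have a real $2\times2$ system on the line. We show that, on an interval containing a single barrier, its Green's function is $\approx e^{-d}$, where $d$ is the Agmon distance. The argument needs no information about turning points, and so it covers the trapped null geodesics. It handles all frequencies except those near $\pm m$.

\subsubsection*{The threshold}
Just below $\omega=m$ there are two barriers with a well between them. We cut the line inside the well and sum the multiple reflections. The Green's function acquires a denominator $1-\rho e^{i\Phi}$ with $1-|\rho|^{2}=\epsilon$, whose phase is monotone in $\omega$.

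\subsubsection*{The upper bound}
Where $m-\omega\asymp S$, the reflected term has $L^{1}$ norm of order $\epsilon^{1/2}S^{3/4}$ and total variation of order $\epsilon^{-1/2}S^{-3/4}$, uniformly in $r$. The product of these does not depend on $\epsilon$ or $S$, and this gives the exponent $1/2$.

\subsubsection*{The lower bound}
We test the propagator at a single resonance and apply the uniform boundedness principle.

\subsection{Scalar fields}
On a rotating black hole the Klein--Gordon equation can have exponentially growing solutions~\cite{SR}. Without rotation our proof applies to it.

\begin{theorem}\label{thm:KG}
Let $a=0$, $|Q|<M$ and $m>0$. Theorems~\ref{thm:main}, \ref{thm:Lp} and~\ref{thm:schwartz} hold for $\Box_{g}\Psi=m^{2}\Psi$, with $\Psi_{0}$ denoting the pair $(\Psi,\partial_{t}\Psi)|_{t=0}$.
\end{theorem}

\subsection{Structure of the paper}
Section~\ref{sec:equation} sets up the equation and separates variables. Section~\ref{sec:prelim} contains the ODE estimates, which Section~\ref{sec:green} uses to describe the Green's function. The upper bound is proved in Section~\ref{sec:upper}. Section~\ref{sec:sharp} proves the lower bound and completes the proofs of Theorems~\ref{thm:main}--\ref{thm:schwartz}. Theorem~\ref{thm:KG} is proved in the appendix.

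\section{The Dirac equation on Kerr--Newman}\label{sec:equation}

\subsection{Hamiltonian form}
Define $x$ by $dx/dr=(r^{2}+a^{2})/\Delta$ and $x(r_{0})=0$. Put $x_{R}=x(R)$ and $w=\sqrt\Delta/(r^{2}+a^{2})$. Let $\sigma_{i}$ and $\tau_{i}$ be Pauli matrices acting on the two factors of $\mathbb C^{2}\otimes\mathbb C^{2}$. The second factor is the spinor bundle of $\sphere^{2}$ in the polar frame, with Dirac operator
\[
  \slashed D=\tau_{1}\big(D_{\theta}-\tfrac i2\cot\theta\big)+\frac{\tau_{2}D_{\varphi}}{\sin\theta}.
\]
The standard rescaling \cite{Chandra,Page,FKSY03} replaces $\Psi$ by a spinor $\psi$ with $|\psi|\asymp r|\Psi|$ on $r\geq r_{0}$. The Dirac equation becomes $iJ\partial_{t}\psi=H_{0}\psi$, where
\begin{align*}
  H_{0}&=\sigma_{3}D_{x}+w\sigma_{1}(\slashed D+am\cos\theta\,\tau_{3})+mrw\,\sigma_{2}
  +\frac{aD_{\varphi}+Zr}{r^{2}+a^{2}},\\
  J&=1+aw\sin\theta\,\sigma_{1}\tau_{2}.
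\end{align*}
Conventions for the signs of $\varphi$, $Z$ and $\tau_{3}$ vary; they play no role below.

Since $\sup|aw|<1$, this is a symmetric hyperbolic system on $\reals_{x}\times\sphere^{2}$ with bounded propagation speed. It obeys the conservation law
\begin{equation}\label{eq:cons}
  \partial_{t}\int_{\sphere^{2}}\ang{J\psi,\psi}+\partial_{x}\int_{\sphere^{2}}\ang{\sigma_{3}\psi,\psi}=0 .
\end{equation}
The operator $H=J^{-1}H_{0}$ is elliptic, and the propagator $U(t)=e^{-itH}$ is unitary for $\ang{J\cdot,\cdot}_{L^{2}}$. The antilinear map $\psi\mapsto\sigma_{1}\tau_{3}\overline{\psi(x,\theta,-\varphi)}$ commutes with $H_{0}$ and $J$, so it exchanges $U(t)$ and $U(-t)$. We call it time reversal.

\subsection{Separation of variables}
The operator $H_{0}-\omega J$ involves the angles only through $D_{\varphi}$ and
\[
  A(\omega)=\slashed D+am\cos\theta\,\tau_{3}-a\omega\sin\theta\,\tau_{2},
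\]
a smooth, bounded perturbation of $\slashed D$ which is self-adjoint for real $\omega$. On the subspace $D_{\varphi}=k\in\mathbb Z+\frac12$, the eigenvalues of $\slashed D$ are $\pm(|k|+\frac12+n)$, $n=0,1,\dots$. Those of $A(\omega)$ on this subspace are simple, because only one solution of the angular ODE is square integrable at $\theta=0$.

We may therefore label the \emph{modes} by an index $j$, which includes $k$. The eigenvalues $\lambda_{j}(\omega)$ and the rank one projections $\Pi_{j}(\omega)$ are real analytic. Let $L=L_{j}\geq2$ be one plus the modulus of the corresponding eigenvalue of $\slashed D$. There are $O(n^{2})$ modes with $L\leq n$, and
\[
  |\lambda_{j}(\omega)|=L+O(1+|\omega|),\qquad|\lambda_{j}'(\omega)|\leq|a| .
\]
We set $\Lambda=2+|\omega|+|\lambda|$ and consider only parameters with $|k|\lesssim\Lambda$, as holds for every mode. For $|\omega|\leq2m$ we have $\Lambda\asymp L$. A dot denotes the total $\omega$-derivative along $\lambda=\lambda_{j}(\omega)$, and $\partial$ denotes $\partial_{\omega}$ or $\partial_{\lambda}$.

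As in \cite{Chandra,FKSY02}, a rotation makes the radial equation real. Let $\chi=\arg(\lambda+imr)\in(0,\pi)$, and for $X=(u,v)$ define a unitary matrix $\cU=\cU(x,\lambda)$ by
\[
  \cU X=(e^{-i\chi/2}X_{1},\,e^{i\chi/2}X_{2}),\qquad
  X_{1}=\frac{u-iv}{\sqrt2},\quad X_{2}=\frac{u+iv}{\sqrt2}.
\]
Its $\lambda$-derivative is bounded. It conjugates the radial part of $H_{0}-\omega J$ to the operator $X\mapsto(-v'+\beta u,\ u'-\alpha v)$, where
\begin{gather*}
  \alpha=b+p,\qquad\beta=b-p,\qquad b=wB,\qquad p=\frac{P}{r^{2}+a^{2}},\\
  B=\sqrt{\lambda^{2}+m^{2}r^{2}},\qquad
  P=\omega(r^{2}+a^{2})-ak-Zr+\frac{m\lambda\Delta}{2B^{2}}.
\end{gather*}
The homogeneous equation is thus
\begin{equation}\label{eq:sys}
  u'=\alpha v,\qquad v'=\beta u,
\end{equation}
with $\alpha+\beta>0$ and $\alpha\beta=N/(r^{2}+a^{2})^{2}$, where $N=\Delta B^{2}-P^{2}$.

The Wronskian $W(X,\tilde X)=u\tilde v-v\tilde u$ of two solutions is constant. For real parameters, so is the flux
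\[
  \cF(X)=2\Im(\bar uv)=|X_{1}|^{2}-|X_{2}|^{2}=-iW(\bar X,X).
\]
If $\cF(X)<0\leq\cF(\tilde X)$, then
\begin{equation}\label{eq:flux}
  |W(X,\tilde X)|\geq(|X_{2}|-|X_{1}|)|\tilde X_{1}|\geq\frac{|\cF(X)|\,|\tilde X|}{2|X|}.
\end{equation}
The Green's function with left solution $X_{a}$ and right solution $X_{b}$ is
\[
  G(x,y)=G(y,x)^{T}=\frac{X_{b}(x)X_{a}(y)^{T}}{W(X_{b},X_{a})},\qquad x>y .
\]

The map $(u,v)\mapsto(\bar v,\bar u)$ preserves the flux and turns \eqref{eq:sys} into the system with parameters $(-\bar\omega,-k,-\bar\lambda,-Z)$. Our hypotheses are invariant under this change, so \emph{in all radial estimates we assume $\omega\geq0$}. We write
\[
  \kappa=\sqrt{m^{2}-\omega^{2}},\qquad c_{0}=Mm^{2}-Z\omega,\qquad c=c_{0}-2M\kappa^{2},
\]
with the branch of $\kappa$ which has $\Re\kappa>0$ for $\Im\omega>0$. By \eqref{eq:charge}, $c_{0}$ and $c$ are positive near $\omega=m$.

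\section{Analytic preliminaries}\label{sec:prelim}

\subsection{Agmon estimates with polynomial loss}
Let $T(y,x)$ be the transfer matrix of \eqref{eq:sys}, and let $d(x,y)=|\int_{x}^{y}\sqrt{(\alpha\beta)_{+}}|$ be the Agmon distance. Call an interval $I$ \emph{tame} if $|I|+\sup_{I}(|\alpha|+|\beta|)\lp1$ and $\alpha,\beta$ have a bounded number of intervals of monotonicity in $I$. Our coefficients are $O(\Lambda)$ and semialgebraic in $(r,\omega,k,\lambda)$, so every interval of length $\lp1$ is tame.

\begin{lemma}\label{lem:agmon}
Let $[x,y]$ be tame.
\begin{enumerate}[(a)]
\item $\norm{T(y,x)^{\pm1}}\lp e^{d(x,y)}$.
\item Suppose $\alpha,\beta\geq0$ on $[x,y]$, and let $X$ be a real solution. If $uv\geq0$ at $x$, then $|X(y)|\approx e^{d(x,y)}|X(x)|$. If $uv\leq0$ at $y$, then $|X(x)|\approx e^{d(x,y)}|X(y)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta=\Lambda^{-C}$ with $C$ large. By tameness, the function
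\[
  h=2\sqrt{\delta(1+|\alpha|+|\beta|)}+\big|(\log(|\alpha|+\delta))'\big|+\big|(\log(|\beta|+\delta))'\big|
\]
has integral $O(\log\Lambda)$. Put $F=(|\beta|+\delta)|u|^{2}+(|\alpha|+\delta)|v|^{2}\approx|X|^{2}$. Then
\[
  F'=|\beta|'|u|^{2}+|\alpha|'|v|^{2}+2\Re(u\bar v)\big[(|\beta|+\delta)\alpha+(|\alpha|+\delta)\beta\big].
\]
The bracket has modulus at most $2(\alpha\beta)_{+}+\delta(|\alpha|+|\beta|)$, while $2|uv|\leq F/\sqrt{(|\alpha|+\delta)(|\beta|+\delta)}$. Hence $|F'|\leq(2\sqrt{(\alpha\beta)_{+}}+h)F$, which gives (a).

In (b), the quadrant $u,v\geq0$ is forward invariant. There $F_{1}=\sqrt{\beta+\delta}\,u+\sqrt{\alpha+\delta}\,v\approx|X|$, and differentiation gives $F_{1}'\geq(\sqrt{\alpha\beta}-h)F_{1}$. This and (a) prove the first claim. The second follows on replacing $(x,v)$ by $(-x,-v)$.
\end{proof}

We say that $[x_{a},x_{b}]$ has \emph{one barrier} if there are points $x_{1}\leq x_{2}$ in it with $\alpha,\beta\geq0$ on $(x_{1},x_{2})$ and $d(x_{a},x_{1})+d(x_{2},x_{b})=O(1)$. For bounded $\Lambda$ every tame interval has one barrier, with $x_{1}=x_{2}=x_{b}$.

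\begin{lemma}\label{lem:green}
Let $[x_{a},x_{b}]$ be tame with one barrier. Let $X_{a}$ and $X_{b}$ be solutions with $v/u=\mu_{a}$ at $x_{a}$ and $v/u=\mu_{b}$ at $x_{b}$, respectively. Assume that $|\mu_{a}|+|\mu_{b}|\lp1$ and $-\Im\mu_{a}\gp1$, and that one of the following holds:
\begin{enumerate}[(i)]
\item $\Im\mu_{b}\gp1$;
\item $x_{2}=x_{b}$, $\mu_{b}$ is real, and $\mu_{b}\leq0$.
\end{enumerate}
Then $|G(x,y)|\approx e^{-d(x,y)}$ on $[x_{a},x_{b}]^{2}$. Moreover, for some $C$, changing $\alpha,\beta,\mu_{a},\mu_{b}$ by complex quantities of size at most $\varepsilon\leq\Lambda^{-C}$ changes $G(x,y)$ by $\lp\varepsilon e^{-d(x,y)}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:agmon}, $\norm{T(y,x)}\approx e^{d(x,y)}$ throughout the interval. Normalize $|X_{a}(x_{a})|=|X_{b}(x_{b})|=1$. The matrix with columns $\Re X_{a}(x_{a})$ and $\Im X_{a}(x_{a})$ has inverse $\lp1$. Since $T$ is real, $|X_{a}(x)|\approx e^{d(x_{a},x)}$. Likewise $|X_{b}(x)|\approx e^{d(x,x_{b})}$, using Lemma~\ref{lem:agmon}(b) in case (ii). Evaluating \eqref{eq:flux} at $x_{a}$ gives $|W(X_{b},X_{a})|\approx e^{d(x_{a},x_{b})}$, and the first claim follows.

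A change in $\alpha,\beta$ adds a diagonal potential $V$ to the operator. A change in $\mu_{a}$ or $\mu_{b}$ adds a point mass, at the endpoint, to the first entry of $V$. The total mass of $V$ is $\lp\varepsilon$. By the triangle inequality for $d$, the kernel of $G(VG)^{n}$ is at most $\Lambda^{C}(\Lambda^{C}\varepsilon)^{n}e^{-d(x,y)}$. Summing the Neumann series proves the second claim.
\end{proof}

We mostly use the second claim to bound parameter derivatives of $G$.

\subsection{The angular projections}

\begin{lemma}\label{lem:angular}
For $|\omega|\leq2m$ and every $n'$, there is an $n$ such that
\[
  \norm{\Pi_{j}Y}_{L^{\infty}}+\|\dot\Pi_{j}Y\|_{L^{\infty}}\lesssim L^{-n'}\norm{Y}_{C^{n}(\sphere^{2})} .
\]
Also $\|\dot\Pi_{j}\|_{L^{2}\to L^{2}}\lp1$.
\end{lemma}

\begin{proof}
We have $\Pi_{j}=(1+\lambda_{j}^{2})^{1-n}(1+A^{2})^{-1}\Pi_{j}(1+A^{2})^{n}$, so the first claim follows from the second and Sobolev embedding. For the second it suffices to show that, for fixed $k$, the eigenvalues near $\lambda_{j}$ are separated by $\gp1$. Finitely many modes are handled by compactness, so let $|\lambda|$ be large.

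After multiplication by $\sqrt{\sin\theta}$ and a constant change of basis, the angular equation is
\[
  u'=(b_{1}+\lambda)v-b_{2}u,\qquad v'=(b_{1}-\lambda)u+b_{2}v,
\]
with $b_{1}=k/\sin\theta-a\omega\sin\theta$ and $b_{2}=\pm am\cos\theta$. Replacing $v$ by $-v$ changes the signs of $b_{1}$ and $\lambda$, so we may take $k>0$. Then in $(0,\pi/2]$ we have $b_{1}>|\lambda|$ on an initial interval and $|b_{1}|\leq|\lambda|$ on the rest.

Let $X$ be the real solution vanishing at $\theta=0$. On the initial interval $(uv)'\geq0$, so $uv\geq0$ and $(|X|^{2})'\geq-C|X|^{2}$. On the rest, the proof of Lemma~\ref{lem:agmon}(a) applies with $d=0$, since $b_{2}$ adds only $O(1)$ to $F'/F$. Thus $|X(\theta)|\lp|X(\pi/2)|$ on $(0,\pi/2]$.

The polar angle of $X(\pi/2)$ has $\lambda$-derivative $-\int_{0}^{\pi/2}|X|^{2}/|X(\pi/2)|^{2}$, which is therefore of size $\lp1$. The same holds, with the opposite sign, for the solution vanishing at $\theta=\pi$. The difference of the two angles changes by $\pi$ between consecutive eigenvalues, which gives the separation.
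\end{proof}

\subsection{The barriers}
Let $r_{L}=L^{2}/c_{0}(m)$. This is approximately the radius of the stable circular orbit.

\begin{lemma}\label{lem:barrier}
There is a $C_{0}$ so that the following hold for large $\Lambda$.
\begin{enumerate}[(a)]
\item The set $\{N>0\}$ is an interval, possibly empty, if $\omega\geq m$. It is a half-line if $\lambda=\lambda_{j}(\omega)$ and $\omega\leq m-C_{0}L^{-2}$.
\item Let $\lambda=\lambda_{j}(\omega)$ and $|\omega-m|\leq C_{0}L^{-2}$. Then $\{N>0\}$ meets $r\leq r_{L}-CL$ in an interval. For $\omega<m$ it meets $r\geq r_{L}+CL$ in a half-line. The region $|r-r_{L}|\leq CL$ has Agmon length $O(1)$. If $K$ is fixed, $L$ is large and $|\omega-m|\leq L^{-5}$, then $N<0$ on $[r_{L}-CL,K^{2}L^{4}]$.
\item In the setting of (b),
\[
  d(-\infty,x(r_{L}))=2L\log L+O(L),\qquad d(-\infty,x_{R})\leq4\gamma(R)L+O(1).
\]
If $k=\frac12$, then $d(-\infty,x_{R})=(4\gamma(R)+o(1))L$.
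\end{enumerate}
\end{lemma}

\begin{proof}
Primes denote $r$-derivatives in this proof. Fix a large $R_{1}$, and first consider $r\leq R_{1}$. There $B'$, $B''$ and the first two derivatives of $P-\omega r^{2}$ are bounded. We also have $(\sqrt\Delta)'\geq1$ and $(\sqrt\Delta)''=-(r_{+}-M)^{2}\Delta^{-3/2}$. Hence
\begin{align*}
  (\sqrt\Delta B+P)'&\geq B+2\omega r-C>0,\\
  (\sqrt\Delta B-P)''&\leq-(r_{+}-M)^{2}B\Delta^{-3/2}+C\Delta^{-1/2}-2\omega<0
\end{align*}
for large $\Lambda$, where we used $B\geq\max(|\lambda|,mr_{+})$. Each of the two functions is therefore positive on an interval. Their sum is positive and their product is $N$. So $\{N>0\}\cap(r_{+},R_{1}]$ is an interval.

For $r\geq R_{1}$ we expand:
\begin{equation}\label{eq:N}
  N=\kappa^{2}r^{4}-2c_{0}r^{3}+\lambda^{2}r^{2}+N_{1},\qquad
  |N_{1}|+r|N_{1}'|\lesssim(1+\omega)\Lambda r^{2}+\Lambda^{2}r .
\end{equation}
Choose a small $\delta$ first, and then $R_{1}$. If $\omega\geq\delta\Lambda$, then $N<0$ on $r\geq R_{1}$. If $\omega\leq\delta\Lambda$, the error in \eqref{eq:N} is a small multiple of $\lambda^{2}r^{2}$. In that case $N/r^{3}$ is decreasing when $\omega\geq m$, and $N>0$ when $\kappa^{2}\lambda^{2}\geq2c_{0}^{2}$. This proves (a).

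In the setting of (b), \eqref{eq:N} gives
\[
  (N/r^{4})'=2r^{-3}\big(c_{0}r-L^{2}+O(L+L^{2}/r)\big).
\]
So $N/r^{4}$ decreases on $[R_{1},r_{L}-CL]$ and increases on $[r_{L}+CL,\infty)$. In between, $|\alpha\beta|\lesssim L^{-2}$. The last claim of (b) is read off from \eqref{eq:N}.

For (c), the Agmon length element is $\sqrt{N_{+}}\,dr/\Delta\leq B\,dr/\sqrt\Delta$. This gives the bound on $d(-\infty,x_{R})$. If $k=\frac12$, then $P$ is bounded on $r\leq R$, and dominated convergence gives the asymptotics. Finally, \eqref{eq:N} gives $\sqrt{N_{+}}=Lr+O(r+L+r^{2}/L)$ on $[R,r_{L}]$, so this interval has Agmon length $L\log r_{L}+O(L)$.
\end{proof}

\subsection{The solutions at the two ends}
Put $\tilde\alpha=\alpha\,dx/dr$. For complex $|r|\geq C\Lambda$, including $r=\infty$, the coefficients are holomorphic and $\tilde\alpha=(m+\omega)(1+O(\Lambda/|r|))$. Setting $u=\tilde\alpha^{1/2}\mathsf y$ turns \eqref{eq:sys} into
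\begin{equation}\label{eq:coulomb}
  \frac{d^{2}\mathsf y}{dr^{2}}=\Big(\kappa^{2}-\frac{2c}{r}+V_{1}\Big)\mathsf y,\qquad
  |V_{1}|\lesssim\frac{\Lambda^{2}}{|r|^{2}},
\end{equation}
with $V_{1}$ holomorphic in $r$, $\omega$ and $\lambda$.

\begin{lemma}\label{lem:ends}
Let $\omega\neq m$. There are solutions $X_{\pm}$, holomorphic in $(\omega,\lambda)$ near the given real values, which decay exponentially as $x\to\pm\infty$ when $\Im\omega>0$. For real parameters, $\cF(X_{-})<0\leq\cF(X_{+})$. With $\mu_{\pm}=v_{\pm}/u_{\pm}$, the following hold.
\begin{enumerate}[(a)]
\item At $\xh=-C\log\Lambda$ we have $|\mu_{-}|+|\partial\mu_{-}|\lp1$ and $\Im\mu_{-}\leq-\frac13$. For $x\leq\xh$, the vector $e^{i\omega x}X_{-}(x)/u_{-}(\xh)$ and its $\partial$-derivatives are $\lp1$.
\item Suppose $|\kappa|\gp1$. At $x_{\infty}=x(\Lambda^{C})$ we have $|\mu_{+}|+|\partial\mu_{+}|\lp1$. There $\mu_{+}<0$ if $\omega<m$, and $\Im\mu_{+}\gp1$ if $\omega>m$. Put $\xi=\sqrt{(\omega^{2}-m^{2})_{+}}$. For $x\geq x_{\infty}$, the vector $e^{-i\xi r}X_{+}(x)/u_{+}(x_{\infty})$ and its $\partial$-derivatives are $\lp\log r$. If $\omega<m$ they are $\lp1$ and decay exponentially.
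\end{enumerate}
\end{lemma}

\begin{proof}
(a) The ratio $\varsigma=X_{1}/X_{2}$ satisfies $\varsigma'=2ip\varsigma-ib(1+\varsigma^{2})$. The function $b=O(\Lambda\sqrt\Delta)$ decays exponentially as $x\to-\infty$. So for parameters within $\Lambda^{-C}$ of the real ones, we can solve
\[
  \varsigma(x)=-i\int_{-\infty}^{x}e^{2i\int_{y}^{x}p}\,b\,(1+\varsigma^{2})\,dy
\]
by contraction on $x\leq\xh$, with $|\varsigma|\leq\frac12$. Cauchy's estimate gives $|\partial\varsigma|\lp1$. Now $\mu_{-}=i(\varsigma-1)/(\varsigma+1)$ and $X_{2}'=-i(p-b\varsigma)X_{2}$. The functions $b\varsigma$ and $\partial(p-\omega-b\varsigma)$ have $L^{1}$ norm $\lp1$ on $x\leq\xh$, and the claims follow.

(b) Write $\mathsf y_{r}/\mathsf y=-\kappa+h$. Then \eqref{eq:coulomb} is solved by
\[
  h(r)=\int_{r}^{\infty}e^{-2\kappa(r'-r)}\Big(h^{2}+\frac{2c}{r'}-V_{1}\Big)dr' ,
\]
where the path is horizontal if $\omega<m$ and vertical if $\omega>m$. This is a contraction in the quadrant $\Re r\geq(\Lambda+|\kappa|^{-1})^{C}$, $\Im r\geq0$, also for nearby complex parameters, and it defines $X_{+}$. For $C$ large, $\mu_{+}$ differs from $-\kappa/(m+\omega)$ by a small relative error on the whole real half-line. This gives the signs of $\mu_{+}$ and of the flux.

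If $|\kappa|\gp1$, we get $|h|+|\partial h|\lp1/r$. For $\omega>m$, conservation of $|u_{+}|^{2}\Im\mu_{+}$ shows that $|u_{+}|\asymp|u_{+}(x_{\infty})|$. For $\omega<m$, $u_{+}$ decays at a rate of at least $\kappa/2$. Integrating the bound for $\partial h$ gives the derivative estimates.
\end{proof}

From now on $G$ is the Green's function of the pair $X_{-},X_{+}$. It exists for all real $\omega\neq m$, by \eqref{eq:flux}. We keep $\xh$ and $x_{\infty}$ fixed while $(\omega,\lambda)$ varies by bounded amounts. Note that $d(-\infty,\xh)=O(1)$.

\section{The Green's function}\label{sec:green}

In this section we describe $G(x,y)$ for $0\leq y\leq x_{R}$ and \emph{all} $x\in\reals$. Put $s=|\omega-m|$ and $x_{-}=\min(x,0)$. For each mode, and for large constants $C_{1}$ and $L_{0}$, we divide $[0,2m]\setminus\{m\}$ into three zones:
\begin{itemize}
\item the \emph{inner zone} $0<s\leq L^{-C_{1}}$;
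\item the \emph{well zone} $\omega<m$, $L^{-C_{1}}\leq s\leq C_{0}L^{-2}$, used only when $L\geq L_{0}$;
\item the \emph{regular zone}, which is the rest.
\end{itemize}

\begin{proposition}\label{prop:regular}
In the regular zone, and also for $\omega\geq2m$ and any real $\lambda$,
\[
  G(x,y)=e^{-i\omega x_{-}+i\xi r}\,\Gamma,\qquad|\Gamma|+|\partial\Gamma|\lp\log(2+r),
\]
where $r=r(x)$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:barrier}(a) and~\ref{lem:ends}, Lemma~\ref{lem:green} applies on $[\xh,x_{\infty}]$ and gives $|G|+|\partial G|\lp1$ there. Outside this interval the columns of $G(\cdot,y)$ are multiples of $X_{\pm}$, and Lemma~\ref{lem:ends} applies.
\end{proof}

In the other two zones we choose a matching point $\xs>x_{R}+1$ and a solution $E$ with $\cF(E)=1$. For $\omega<m$, $X_{+}$ is a multiple of a real solution. We can therefore normalize it so that
\begin{equation}\label{eq:Phi}
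  X_{+}=E+e^{i\Phi}\bar E,\qquad\Phi\in\reals .
\end{equation}
In the well zone we take $\xs=x(r_{L})$ and $E(\xs)=(1,i)/\sqrt2$. In the inner zone $E$ is an outgoing WKB solution, which we construct next.

\subsection{The far region in the inner zone}
The Levi-Civita substitution $r=z^{2}$, $\mathsf y=z^{1/2}\phi$ turns \eqref{eq:coulomb} into
\begin{equation}\label{eq:osc}
  \phi''=(q+V_{2})\phi,\qquad q=4\kappa^{2}z^{2}-8c,\qquad|V_{2}|+|\dot V_{2}|\lesssim L^{2}/|z|^{2}.
\end{equation}
In this subsection primes denote $z$-derivatives. We have $\cF(X)=\Im(\bar\phi\phi')$ and
\begin{equation}\label{eq:convert}
  u=(\tilde\alpha z)^{1/2}\phi,\qquad v=\tfrac12(\tilde\alpha z)^{-1/2}\big(\phi'+O(1/z)\phi\big).
\end{equation}
Let $\zs=KL^{2}$ with $K$ large, and let $\xs$ be the corresponding point. Put
\[
  \varpi=\sqrt{-q},\qquad\cA(z)=\int_{0}^{z}\varpi,\qquad\fw=1+(|q|+s^{1/3})^{-1/2}.
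\]
The constant $C_{1}$ is chosen after $K$, and the constants in the next lemma do not depend on it.

\begin{lemma}\label{lem:inner}
In the inner zone there is a solution $E$ with $\cF(E)=1$ such that $|E|+s|\dot E|\lp1$ and $|v/u|\asymp\Im(v/u)\asymp1/\zs$ at $\xs$. It has the following properties.
\begin{enumerate}[(a)]
\item If $\omega>m$, then $E$ is a multiple of $X_{+}$. For $x\geq\xs$ we have $E=e^{i\cA}E_{0}$ with $|E_{0}|+s|\dot E_{0}|\lp s^{-1/4}$.
\item If $\omega<m$, then $\Phi=2\pi c/\kappa-\pi/2-2\cA(\zs)$, and so $\dot\Phi\asymp s^{-3/2}$. For $x\geq\xs$,
\begin{equation}\label{eq:Xplus}
  |X_{+}|+s^{3/2}|\dot X_{+}|\lesssim s^{-1/4}\fw .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Liouville--Green theorem \cite[Ch.~6, Theorem 11.1]{Olver} in the following form. Suppose that $\Im\cA$ increases along a ray going to infinity, and that
\[
  \mathcal V=\int\big(|\varpi^{-1/2}(\varpi^{-1/2})''|+|V_{2}/\varpi|\big)|dz|\leq1
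\]
along it. Then \eqref{eq:osc} has a solution
\begin{equation}\label{eq:LG}
  \phi_{E}=\varpi^{-1/2}e^{i(\cA(z)-\cA(\zs))}(1+\varepsilon(z)),\qquad
  |\varepsilon|+|\varepsilon'/\varpi|\lesssim\mathcal V,\quad\varepsilon(\infty)=0 .
\end{equation}
It is given by a uniformly convergent Volterra series, so it is holomorphic in parameters.

For $\omega>m$ we use the rays with direction $e^{i\pi/4}$ in the sector $0\leq\arg(z-\zs)\leq\pi/4$. On these $0\leq\arg\varpi\leq\pi/4$. For $\omega<m$ we use the ray $\zs+i[0,\infty)$. On it $\arg\varpi$ is small, because $\kappa\zs$ is small. In both cases $\Im\cA$ increases, $|\varpi|^{2}\asymp1+s|z|^{2}$, and $\mathcal V\lesssim s^{1/2}+K^{-1}$ is small. For a small fixed $\delta$, all of this persists under complex changes of $\omega$ by $\delta s$ and of $\lambda$ by $\delta$.

The flux of $\phi_{E}$ is close to $1$. We let $E$ be the positive multiple of the corresponding solution of \eqref{eq:sys} which has flux $1$. The bounds at $\xs$ and on $E_{0}$ follow from \eqref{eq:convert}, \eqref{eq:LG} and Cauchy's estimate, since $(z/\varpi)^{1/2}\lesssim s^{-1/4}$ for $\omega>m$. For $\omega>m$, both $E$ and $X_{+}$ decay exponentially along our rays, so they are proportional. This proves (a).

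Now let $\omega<m$. By \cite[Ch.~7, Theorems 2.1 and 2.2]{Olver}, equation \eqref{eq:coulomb} has a solution asymptotic to $e^{\kappa r}r^{-c/\kappa}$, uniformly in $0\leq\arg r\leq\pi$. The corresponding solution $\phi_{\uparrow}\sim z^{-1/2-2c/\kappa}e^{\kappa z^{2}}$ of \eqref{eq:osc} decays along the vertical ray, so $\phi_{E}=C_{E}\phi_{\uparrow}$ for a constant $C_{E}$.

The function $i\cA(z)-\kappa z^{2}+(2c/\kappa)\log z$ has a limit as $z\to\infty$ in the upper half-plane. On the imaginary axis its imaginary part equals $\pi c/\kappa$. Also $\arg(z/\varpi)^{1/2}\to\pi/4$. Therefore
\[
  \arg C_{E}=\pi c/\kappa+\pi/4-\cA(\zs).
\]
On the positive real axis, $\Im\phi_{\uparrow}$ is a solution which is $o(|\phi_{\uparrow}|)$. It is nonzero, because $\phi_{E}$ has nonzero flux. So it is the decaying solution, and $e^{i\Phi}=-e^{2i\arg C_{E}}$. This is the stated formula. Since $\dot\cA(\zs)=O(L^{6})$, we get $\dot\Phi\asymp s^{-3/2}$ for $C_{1}$ large.

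It remains to prove \eqref{eq:Xplus}. Let $\phi$ correspond to $X_{+}$. Then $\dot\phi$ solves \eqref{eq:osc} with a forcing term $O(z^{2})\phi$. At $\zs$, the Cauchy data of $\phi$ and of $s^{3/2}\dot\phi$ are $O(1)$.

Put $\delta_{1}=s^{1/3}$, and define $z_{1}\asymp s^{-1/2}$ by $q(z_{1})=\delta_{1}$. On $[\zs,z_{1}]$ the function $q_{1}=\max(-q,\delta_{1})$ is nonincreasing. Hence the norm $\mathsf n(\phi)=(|\phi'|^{2}+q_{1}|\phi|^{2})^{1/2}$ satisfies
\[
  \mathsf n'\leq q_{1}^{-1/2}\big(|q+q_{1}|+|V_{2}|\big)\mathsf n+|\text{forcing}| .
\]
The function $q+q_{1}$ is $O(\delta_{1})$ and is supported in an interval of length $O(\delta_{1}s^{-1/2})$. So the coefficient of $\mathsf n$ has integral $\lesssim1+L^{2}s^{1/2}\lesssim1$. Also $\int z^{2}q_{1}^{-1/2}dz\lesssim s^{-3/2}$. Gronwall's inequality gives $\mathsf n(\phi)+s^{3/2}\mathsf n(\dot\phi)\lesssim1$, and \eqref{eq:Xplus} follows for $z\leq z_{1}$.

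For $z\geq z_{1}$ put $\zeta=\delta_{1}^{1/2}(z-z_{1})$. There
\[
  \delta_{1}/2\leq q+V_{2}\lesssim\delta_{1}(1+\zeta)^{2},\qquad z\lesssim s^{-1/2}(1+\zeta).
\]
Both $\phi$ and $\dot\phi$ decay at infinity. The maximum principle, applied to real and imaginary parts, gives first $|\phi|\lesssim\delta_{1}^{-1/2}e^{-\zeta/2}$ and then $|\dot\phi|\lesssim s^{-3/2}\delta_{1}^{-1/2}e^{-\zeta/3}$. Integrating the equations from infinity gives $|\phi'|+s^{3/2}|\dot\phi'|\lesssim e^{-\zeta/4}$. These bounds imply \eqref{eq:Xplus}.
\end{proof}

\subsection{Multiple reflections}
Let $G^{\flat}$ be the Green's function of the pair $X_{-},E$. Let $\be=\bar E+\rho E$ be the multiple of $X_{-}$ of this form, and put
\[
  \epsilon=1-|\rho|^{2}=-\cF(\be)>0 .
\]
Since $W(E,\be)=-i$, we have $G^{\flat}(x,y)=iE(x)\be(y)^{T}$ for $x>y$. For $\omega>m$ in the inner zone, $G=G^{\flat}$. For $\omega<m$, \eqref{eq:Phi} reads $X_{+}=(1-\rho e^{i\Phi})E+e^{i\Phi}\be$. Hence, for $y<\xs$,
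\begin{equation}\label{eq:reflect}
  G(x,y)=
  \begin{cases}
    G^{\flat}(x,y)+\dfrac{ie^{i\Phi}\be(x)\be(y)^{T}}{1-\rho e^{i\Phi}},&x\leq\xs,\\[3mm]
    \dfrac{iX_{+}(x)\be(y)^{T}}{1-\rho e^{i\Phi}},&x\geq\xs.
  \end{cases}
\end{equation}
Formulas of this type are classical in quantum defect theory~\cite{Seaton}, and analogues appear in~\cite{PSV,SV}.

\begin{lemma}\label{lem:e}
In the inner and well zones, for $\xh\leq x,y\leq\xs$,
\begin{gather*}
  |G^{\flat}|+s|\dot G^{\flat}|+|\be|+s|\dot\rho|\lp1,\qquad
  s|\dot\be(y)|\lp|\be(y)|\approx\epsilon^{1/2}e^{d(-\infty,y)},\\
  s|\dot\epsilon|\lp\epsilon\approx e^{-2d(-\infty,\xs)},\qquad\epsilon=L^{-4L}e^{O(L)} .
\end{gather*}
The constants here do not depend on $C_{1}$. In the well zone we also have $|X_{+}|+|\dot X_{+}|\lp1$ for $x\geq\xs$, and $|\dot\Phi|\lp1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:barrier}(b), the interval $[\xh,\xs]$ has one barrier. So Lemma~\ref{lem:green} gives $s|\dot G^{\flat}|\lp|G^{\flat}|\approx e^{-d}$. Taking $x=\xs$, we get $s|\dot\be(y)|\lp|\be(y)|\approx e^{-d(y,\xs)}$. The bound for $\dot\rho$ follows from $\rho=-iW(\bar E,\be)$, evaluated at $\xs$. At $\xh$ we have $\epsilon=-2|u|^{2}\Im\mu_{-}\asymp|\be|^{2}$, where $u$ is the first component of $\be$. With Lemma~\ref{lem:barrier}(c), this gives the statements involving $\epsilon$.

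In the well zone, apply Lemma~\ref{lem:green} on $[\xs,x_{\infty}]$ to the pair $\bar E,X_{+}$. Its Green's function at $(x,\xs)$ is $iX_{+}(x)\bar E(\xs)^{T}$. This bounds $X_{+}$, $\dot X_{+}$ and $\dot\Phi$ there. Lemma~\ref{lem:ends}(b) extends the bounds beyond $x_{\infty}$.
\end{proof}

Put $\Theta=\Phi+\arg\rho$ if $L\geq L_{0}$, and $\Theta=\Phi$ otherwise. Then
\begin{equation}\label{eq:denom}
  |1-\rho e^{i\Phi}|\asymp\epsilon+\dist(\Theta,2\pi\mathbb Z).
\end{equation}
Indeed $|\rho|\geq\frac12$ when $L\geq L_{0}$, and both sides are $\asymp1$ when $L<L_{0}$. The next lemma is a form of the positivity of Wigner's time delay~\cite{Wigner}.

\begin{lemma}\label{lem:phase}
We have $\dot\Theta\asymp s^{-3/2}$ in the inner zone, and $1\lesssim\dot\Theta\lp1$ in the well zone.
\end{lemma}

\begin{proof}
In the inner zone, $\dot\Phi\asymp s^{-3/2}$ dominates $|\dot\rho|\lp s^{-1}$ once $C_{1}$ is large. In the well zone the upper bound follows from Lemma~\ref{lem:e}. For the lower bound we use that any family of solutions satisfies
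\[
  \frac{d}{dx}W(X,\dot X)=-X^{T}\mathsf DX,\qquad\mathsf D=\diag(-\dot\beta,\dot\alpha).
\]
Here $\mathsf D=1+O(1/r)$, so $\mathsf D\geq\frac12$ for $x\geq x_{1}$, a fixed constant. Recall that $E(\xs)$ does not depend on $\omega$.

First take $X=X_{+}=e^{i\Phi}\bar X_{+}$ and integrate from $\xs$ to $\infty$. This gives
\[
  \dot\Phi=\int_{\xs}^{\infty}X_{+}^{T}\mathsf D\bar X_{+}\,dx\gtrsim1,
\]
because $|X_{+}(\xs)|^{2}=2$ and $\alpha,\beta$ are bounded for $x\geq\xs$.

Next take $X=\be=\rho\bar\be+\epsilon\bar E$ and integrate from $x_{1}$ to $\xs$. This gives
\[
  i\dot\rho=-\rho\int_{x_{1}}^{\xs}\be^{T}\mathsf D\bar\be\,dx
  -\epsilon\int_{x_{1}}^{\xs}\be^{T}\mathsf D\bar E\,dx+W(\be,\dot\be)(x_{1}).
\]
Since $|\be||E|=|G^{\flat}(x,x)|\lp1$, Lemma~\ref{lem:e} shows that the last two terms are $O(e^{CL}\epsilon)=o(1)$. Thus $\Im(\dot\rho/\rho)\geq-o(1)$, and the claim follows for $L_{0}$ large.
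\end{proof}

\section{The upper bound}\label{sec:upper}

Here we prove the following estimate, in which $t_{*}=t+\min(x,0)$ is an advanced time near the horizon.

\begin{theorem}\label{thm:upper}
Let $f$ be smooth and supported in $|t|\leq1$, $r_{0}\leq r\leq R$. Let $\psi$ be the forward solution of $(H_{0}-iJ\partial_{t})\psi=f$. There is an $n$ so that, for each $\gamma>\gamma(R)$,
\[
  |\psi|\leq C_{\gamma}\,\cE_{\gamma}(t_{*})\norm{f}_{C^{n}}\qquad\text{for all }x\in\reals,\ t_{*}\geq16 .
\]
Moreover $\hat\psi=\sum_{j}\psi_{j}$, where
\begin{equation}\label{eq:rep}
  \psi_{j}(\omega,x)=\int\cU(x)G(x,y)\cU(y)^{-1}\,\Pi_{j}(\omega)\hat f(\omega,y)\,dy,
\end{equation}
and $\sum_{j}\int|\psi_{j}|\,d\omega\lesssim\norm{f}_{C^{n}}$, uniformly in $x$ and on $\sphere^{2}$.
\end{theorem}

We first estimate $\sum_{j}\int e^{-i\omega t}\psi_{j}\,d\omega$, and afterwards identify it with $2\pi\psi$. The $L^{1}$ bound follows along the way from the estimates without derivatives, since $|G|\lp1$ in the setting of Proposition~\ref{prop:regular} (the logarithm enters only through $\partial\Gamma$). For the decay estimate we may assume $r\lesssim t_{*}$, by finite speed of propagation.

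Write $e^{-i\omega t}=e^{-i\omega t_{*}}e^{i\omega x_{-}}$. By Lemma~\ref{lem:ends}(a), the functions $e^{i\omega x_{-}}G^{\flat}(x,y)$ and $e^{i\omega x_{-}}\be(x)$ are $\lp1$, with $\omega$-derivatives $\lp1/s$, for all $x\leq\xs$. Let $\mathsf f_{j}$ be the supremum of $|\Pi_{j}\hat f|+|\partial_{\omega}(\Pi_{j}\hat f)|$ over $|\omega|\leq2m$ and over space. By Lemma~\ref{lem:angular}, for every $C$ there is an $n$ with
\begin{equation}\label{eq:sumf}
  \sum_{j}L_{j}^{C}\,\mathsf f_{j}\lesssim\norm{f}_{C^{n}} .
\end{equation}

We use van der Corput's lemma \cite[Ch.~VIII, \S1]{Stein}. It bounds $|\int e^{i\vartheta}F\,d\omega|$ by $C\mu^{-1}(\sup|F|+\int|\dot F|)$ if $\dot\vartheta$ is monotone and $|\dot\vartheta|\geq\mu$. If instead $|\ddot\vartheta|\geq\mu$, the same holds with $\mu^{-1/2}$ in place of $\mu^{-1}$.

\subsection{Regular and high frequencies}
By Proposition~\ref{prop:regular} the phase is $\xi r-\omega t_{*}$. Consider an interval of bounded length on one side of $m$. If $t_{*}\geq2r\sup\dot\xi$, the first derivative test gains $t_{*}^{-1}$. Otherwise $\omega>m$ and $r\gp t_{*}$. Since $\ddot\xi=-m^{2}/\xi^{3}$, the second derivative test then gains $\lp t_{*}^{-1/2}$. So the regular zone of mode $j$ contributes $\lp\mathsf f_{j}\,t_{*}^{-1/2}\log t_{*}$, which sums by \eqref{eq:sumf}.

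For $\omega\geq2m$ we have no lower bound on the eigenvalue gaps, and we treat the modes together. Fix $k$, restrict $\omega$ to a unit interval, and use a smooth partition of unity to restrict $\lambda$ to an interval of length $2$. On the subspace $D_{\varphi}=k$, this interval contains $O(\Lambda)$ eigenvalues of $A(\omega)$.

Let $h(\lambda)$ be $C^{1}$ and supported in that interval. Take the matrix of $h(A(\omega))-h(A(\omega'))$ between the two eigenbases. Its entries are those of $A(\omega)-A(\omega')$ multiplied by difference quotients of $h$, and they vanish outside $O(\Lambda)$ rows and columns. Estimating the Hilbert--Schmidt norm gives
\[
  \norm{h(A(\omega))-h(A(\omega'))}\lesssim\Lambda^{1/2}\sup|h'|\,|\omega-\omega'| .
\]
Write the localized amplitude, including the factors $\cU$, as
\[
  (1+A^{2})^{-1}\,h(\omega,A)\,(1+A^{2})^{n}\hat f .
\]
Here $|h|+|\partial h|\lp(1+\lambda^{2})^{1-n}\log t_{*}$, and $(1+A^{2})^{n}\hat f$ decreases rapidly in $\omega$ together with its derivative. The operator $(1+A^{2})^{-1}\colon L^{2}\to L^{\infty}$ and its $\omega$-derivative are polynomially bounded. So the amplitude is Lipschitz in $\omega$ with values in $L^{\infty}(\sphere^{2})$, and its norm is $O(\Lambda^{-n'}\log t_{*})$ with $n'$ as large as we wish. The phase does not depend on $\lambda$, so the two derivative tests apply as before. Summing the pieces gives $O(t_{*}^{-1/2}\log t_{*})$.

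\subsection{The direct terms near the threshold}
For $x\leq\xs$, the kernel $G^{\flat}$ contributes $\lp\mathsf f_{j}\min(S,t_{*}^{-1})$ on each dyadic range $s\asymp S$. Summing over $S$ gives $\lp\mathsf f_{j}\,t_{*}^{-1}\log t_{*}$.

Now let $x\geq\xs$ and let $\omega>m$ lie in the inner zone. By Lemma~\ref{lem:inner}(a) the phase is $\cA-\omega t_{*}$. On $s\asymp S$ the amplitude has size and total variation $\lp\mathsf f_{j}S^{-1/4}$. We claim that this range contributes
\begin{equation}\label{eq:direct}
  \lp\mathsf f_{j}\min(S^{3/4},t_{*}^{-1/2}).
\end{equation}
The bound $S^{3/4}$ is trivial. Let $K'$ be a large constant.

If $rS\leq K'$, then $|\dot\cA|\lesssim z^{3}\lesssim S^{-3/2}$. Integrating $e^{-i\omega t_{*}}$ by parts gives the bound $S^{-3/4}/t_{*}$. Its geometric mean with $S^{3/4}$ is $t_{*}^{-1/2}$.

If $rS\geq K'$, then
\[
  \cA=\int_{0}^{r}(\xi^{2}+2c/r')^{1/2}dr'=\xi r\,\big(1+O(K'^{-1/2})\big),
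\]
also for complex $\omega$ within $\delta s$. Cauchy's estimate gives $\dot\cA\asymp rS^{-1/2}$ and $-\ddot\cA\asymp rS^{-3/2}$. If $t_{*}\geq2\sup\dot\cA$, the first derivative test gives $S^{-1/4}/t_{*}\leq S^{-3/4}/t_{*}$. Otherwise $|\ddot\cA|\gtrsim t_{*}/S$, and the second derivative test gives $S^{1/4}t_{*}^{-1/2}$.

This proves \eqref{eq:direct}. Its sum over $S$ and $j$ is $O(t_{*}^{-1/2}\log t_{*})$.

\subsection{The reflected terms}
What remains of $e^{i\omega x_{-}}\psi_{j}$ is supported in $\omega<m$. By \eqref{eq:reflect} it has the form
\[
  F=\frac{\cX\otimes h}{1-\rho e^{i\Phi}},\qquad h=\int\be^{T}\cU^{-1}\Pi_{j}\hat f\,dy .
\]
Here $\cX=ie^{i\Phi+i\omega x_{-}}\cU\be(x)$ for $x\leq\xs$, and $\cX=i\,\cU X_{+}(x)$ for $x>\xs$. Set $\fw=1$ unless $\omega$ is in the inner zone and $x>\xs$, and put $\mathsf a_{j}=e^{4\gamma(R)L}\mathsf f_{j}$. Note that $s\approx1$ in the well zone. Lemmas~\ref{lem:barrier}(c), \ref{lem:inner} and~\ref{lem:e} give
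\begin{gather*}
  |h|+s|\dot h|\lp\mathsf a_{j}\epsilon^{1/2},\qquad
  |\cX|+s^{3/2}|\dot\cX|\lp s^{-1/4}\fw,\qquad
  |\dot\rho|+|\dot\Phi|\lp s^{-3/2}.
\end{gather*}

Since $s|\dot\epsilon|\lp\epsilon$, each range $s\asymp S$ splits into $\lp1$ intervals $I$, each in a single zone, on which $\epsilon$ is constant up to a factor $2$. We claim that
\begin{equation}\label{eq:periods}
  \int_{I}\frac{\fw\,d\omega}{|1-\rho e^{i\Phi}|}\lp S,\qquad
  \int_{I}\frac{\fw\,d\omega}{|1-\rho e^{i\Phi}|^{2}}\lp\frac S\epsilon .
\end{equation}
Use $\Theta$ as the variable of integration. By Lemma~\ref{lem:phase} and \eqref{eq:denom}, one period of $\Theta$ contributes $\lp S^{3/2}\log(2/\epsilon)\sup\fw$ to the first integral and $\lp S^{3/2}\epsilon^{-1}\sup\fw$ to the second. We have $\log(2/\epsilon)\lp1$, and there are $\lp S^{-1/2}$ periods. So it suffices to show that the values of $\sup\fw$ add up to $\lp S^{-1/2}$.

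The weight is bounded except where $|q|\leq c$. There $z^{2}\asymp1/S$, so $q$ changes monotonically by $\asymp S^{1/2}$ per period. These periods contribute
\[
  \lesssim\sum_{0\leq l\lesssim S^{-1/2}}(lS^{1/2}+S^{1/3})^{-1/2}\lesssim S^{-1/2},
\]
which proves \eqref{eq:periods}.

It follows that
\[
  \int_{I}|F|\lp\mathsf a_{j}\epsilon^{1/2}S^{3/4},\qquad
  \sup_{I}|F|+\int_{I}|\dot F|\lp\mathsf a_{j}\epsilon^{-1/2}S^{-3/4},
\]
where the bound for the supremum uses $\fw\lesssim S^{-1/6}$. Integrating by parts and taking the geometric mean, we obtain
\[
  \Big|\int_{I}e^{-i\omega t_{*}}F\,d\omega\Big|\lp\mathsf a_{j}\min\big(\epsilon^{1/2}S^{3/4},\,t_{*}^{-1/2}\big).
\]
We sum over $I$ and $S$, and then over $j$ using \eqref{eq:sumf}. The result is at most
\[
  C\norm{f}_{C^{n}}\sup_{L}\,e^{4\gamma(R)L}\min\big(e^{CL}L^{-2L},\ t_{*}^{-1/2}\log t_{*}\big).
\]
Fix $\theta_{0}$ with $1<\theta_{0}<\gamma/\gamma(R)$. If $4L\leq\theta_{0}\ell(t_{*})$, the second entry of the minimum gives $O(\cE_{\gamma}(t_{*}))$. If $4L\geq\theta_{0}\ell(t_{*})$, then $2L\log L-O(L)\geq(\theta_{0}/2-o(1))\log t_{*}$, and the first entry gives $O(t_{*}^{-1/2})$.

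\subsection{The representation formula}
For $\Im\omega>0$, $\hat\psi(\omega)$ lies in $L^{2}$ and solves $(H_{0}-\omega J)\hat\psi=\hat f$. Near a real $\omega\neq\pm m$, the functions $\lambda_{j}$, $\Pi_{j}$ and $X_{\pm}$ are holomorphic, and $W(X_{+},X_{-})\neq0$. For $\Im\omega>0$ the solutions $X_{\pm}$ decay exponentially, so the radial equation has a unique $L^{2}$ solution. Hence $\Pi_{j}\hat\psi=\psi_{j}$ there. Letting $\Im\omega\to0$, we get the same identity for distributions on $\reals\setminus\{\pm m\}$.

Let $\chi_{0}\in C_{c}^{\infty}(\reals)$ equal $1$ near $0$. The operator $\chi_{0}(A(\omega)/l)$ is a locally finite combination of the $\Pi_{j}$, and it tends strongly to the identity as $l\to\infty$. Writing it in terms of $e^{i\tau A(\omega)/l}$ and using Duhamel's formula shows that its $\omega$-derivatives are $O(1/l)$ in norm. Applying it to test functions, we conclude that $\hat\psi=\sum\psi_{j}$ away from $\pm m$.

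The difference $\psi-(2\pi)^{-1}\int e^{-i\omega t}\sum\psi_{j}\,d\omega$ is therefore a sum of terms $e^{\pm imt}$ times polynomials in $t$. It tends to zero as $t\to-\infty$, by the support of $\psi$ and the Riemann--Lebesgue lemma. So it vanishes. This completes the proof of Theorem~\ref{thm:upper}.\qed

\section{Sharpness of the rates}\label{sec:sharp}

All the lower bounds involving $\gamma(R)$ come from one statement.

\begin{proposition}\label{prop:lower}
Let $\gamma\geq0$. Suppose that, for some $C$ and $n$,
\begin{equation}\label{eq:bilinear}
  |\ang{JU(t)\psi_{0},g}|\leq C\,\cE_{\gamma}(t)\norm{\psi_{0}}_{C^{n}}\norm{\ang{x}^{n}g}_{C^{n}}
\end{equation}
for all large $t$, all $\psi_{0}\in\cD_{R}$, and all smooth $g$ supported in $r_{0}\leq r\leq(\log t)^{2}$. Then $\gamma\geq\gamma(R)$.
\end{proposition}

\begin{proof}
Take modes $j$ with $k=\frac12$ and $L\to\infty$. By Lemma~\ref{lem:phase} there is an $\omega_{0}<m$ with $s\in[\frac14L^{-C_{1}},\frac12L^{-C_{1}}]$ and $\Theta(\omega_{0})\in2\pi\mathbb Z$. Evaluate $\be$, $\cU$ and $\epsilon$ at $\omega_{0}$, and let $Y$ be a unit vector in the range of $\Pi_{j}(\omega_{0})$. Fix $0\leq\chi_{0}\in C_{c}^{\infty}((0,1))$ with $\int\chi_{0}=1$, and define
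\[
  f_{1}=\chi_{0}\big(L(x_{R}-x)\big)\frac{\cU\bar\be(x)}{|\be(x_{R})|}\otimes Y,\qquad
  Jg=\chi_{0}\big(x(r_{L})-x\big)\,\cU\be(x)\otimes Y .
\]
The coefficients of \eqref{eq:sys} are $O(L)$, so $|\be|\asymp|\be(x_{R})|$ on the support of $f_{1}$. By Lemmas~\ref{lem:barrier}(b) and~\ref{lem:e}, $|\be|\approx1$ on the support of $g$. The equations for $\be$ and $Y$ then show that every fixed seminorm of $f_{1}$ and $g$ is $\lp1$.

Let $\psi$ be the forward solution with source $f=\chi_{0}(t)e^{-i\omega_{0}t}f_{1}$, and put $\mathsf m(t)=\ang{\psi(t),Jg}$. With $\eta=L^{-C_{2}}\epsilon$, consider
\[
  \mathcal I=\frac1\eta\int\hat{\mathsf m}(\omega)\,\chi_{0}\Big(\frac{\omega-\omega_{0}}{\eta}\Big)d\omega .
\]

We first bound $\mathcal I$ from below. At $\omega_{0}$ we have $\hat f=f_{1}$ and $|1-\rho e^{i\Phi}|\asymp\epsilon$. In \eqref{eq:reflect} the term $G^{\flat}$ is $\lp1$, and so
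\[
  |\ang{\psi_{j}(\omega_{0}),Jg}|\approx\epsilon^{-1}|\be(x_{R})|\approx\epsilon^{-1/2}e^{d(-\infty,x_{R})} .
\]
For $|\omega-\omega_{0}|\leq\epsilon$, the $\omega$-derivative of this pairing is $\lp\epsilon^{-2}|\be(x_{R})|$, by Lemmas~\ref{lem:inner} and~\ref{lem:e}. So for $C_{2}$ large, mode $j$ contributes $\approx\epsilon^{-1}|\be(x_{R})|$ to $|\mathcal I|$. The other modes see only $(1-\Pi_{j}(\omega))Jg$, whose norm is $\lp\eta$ by Lemma~\ref{lem:angular}. By the $L^{1}$ bound in Theorem~\ref{thm:upper}, they contribute $\lp1$ in total. Lemma~\ref{lem:barrier}(c) now gives
\[
  |\mathcal I|\geq\epsilon^{-1/2}e^{(4\gamma(R)-o(1))L}.
\]

On the other hand, $|\mathcal I|\lesssim\int_{0}^{\infty}|\mathsf m(t)|(1+\eta t)^{-2}dt$. Unitarity gives $|\mathsf m|\lp1$. For $t\geq e^{CL}$ the support condition on $g$ holds, and Duhamel's formula with \eqref{eq:bilinear} gives $|\mathsf m(t)|\lp\cE_{\gamma}(t)$. Since $\log(1/\eta)=4L\log L+O(L)$, we have $\ell(1/\eta)=(4+o(1))L$. Therefore
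\[
  |\mathcal I|\lp e^{CL}+\eta^{-1/2}e^{\gamma\ell(1/\eta)}\leq\epsilon^{-1/2}e^{(4\gamma+o(1))L}.
\]
Comparing the two bounds proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\chi_{1}(t)$ rise from $0$ to $1$ on a short interval $[0,\delta]$. Then $\chi_{1}\psi$ is the forward solution with source $-iJ\chi_{1}'\psi$. This source is supported in an annulus slightly larger than $[r_{0},R]$, and its $C^{n}$ norm is controlled by finitely many derivatives of the data. Since $\gamma(R)$ is continuous, Theorem~\ref{thm:upper} gives \eqref{eq:main}.

Let $0\leq\gamma<\gamma(R)$, and consider the continuous seminorms
\[
  \psi_{0}\mapsto\cE_{\gamma}(t)^{-1}\norm{U(t)\psi_{0}}_{L^{1}(r_{0}\leq r\leq(\log t)^{2})},\qquad t\geq16,
\]
on $\cD_{R}$. By Proposition~\ref{prop:lower} they are not equicontinuous. By the Banach--Steinhaus theorem they are unbounded in $t$ for generic $\psi_{0}$. Letting $\gamma\uparrow\gamma(R)$ along a sequence, we find that generically
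\begin{equation}\label{eq:generic}
  \limsup_{t\to\infty}\frac1{\ell(t)}\log\Big(t^{1/2}\norm{\psi(t)}_{L^{1}(r_{0}\leq r\leq(\log t)^{2})}\Big)\geq\gamma(R).
\end{equation}
Powers of $\log t$ are $e^{o(\ell(t))}$, so this and \eqref{eq:main} give \eqref{eq:limsup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
The upper bound follows by integrating \eqref{eq:main} over $r\lesssim t$. For $p\geq3$ the lower bound follows from \eqref{eq:generic} and H\"older's inequality. For $p<3$, H\"older's inequality gives $\norm{\Psi}_{L^{2}}\lesssim t^{3/2-3/p}\norm{\Psi}_{L^{p}}$ on $r\geq r_{0}$. So it suffices to show that, generically, this $L^{2}$ norm does not tend to zero.

Let $x_{1}=x_{R}+1$, and extend $\psi$ by zero to $t<0$. At $x_{1}$ it agrees with $\chi_{1}\psi$. There the reflected term of mode $j$ has $\int|F|^{2}d\omega\leq e^{CL}L^{-4L}$, by \eqref{eq:periods} and Lemma~\ref{lem:e}. The other terms have a bounded sum which decreases rapidly in $\omega$. Hence $\psi(\cdot,x_{1})\in L^{2}(\reals\times\sphere^{2})$. By \eqref{eq:cons} and Plancherel's theorem,
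\[
  \lim_{t\to\infty}\int_{x\geq x_{1}}\ang{J\psi,\psi}
  =\frac1{2\pi}\sum_{j}\int\ang{\sigma_{3}\psi_{j},\psi_{j}}_{L^{2}(\sphere^{2})}(\omega,x_{1})\,d\omega .
\]
At $x_{1}$, the radial part of $\cU^{-1}\psi_{j}$ is a multiple of $X_{+}$. So each integrand is nonnegative, and for $\omega>m$ it is positive unless $\psi_{j}$ vanishes.

Formula \eqref{eq:rep} holds for each mode of $1_{t>0}\psi$, with $\hat f=-iJ\psi_{0}$, by the same argument as before. So for a fixed $j$, the map $\psi_{0}\mapsto\psi_{j}(2m,x_{1})$ is linear, continuous and not identically zero. Since $\psi_{j}$ is continuous at $\omega=2m$, the limit is positive for an open dense set of data.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schwartz}]
Let $\gamma>\gamma(R)$, and let $g$ be smooth and supported in an annulus slightly larger than $[r_{0},R]$. By unitarity, time reversal and \eqref{eq:main},
\[
  |\ang{JU(t)\psi_{0},g}|=|\ang{J\psi_{0},U(-t)g}|\lesssim\cE_{\gamma}(t)\norm{\psi_{0}}_{L^{1}}\norm{g}_{C^{n}} .
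\]
The same holds with $H^{l}\psi_{0}\in\cS$ in place of $\psi_{0}$. So every $H^{l}\psi(t)$ is $O(\cE_{\gamma}(t))$ in one fixed negative Sobolev space on the larger annulus. Interior elliptic regularity gives $|\psi|=O(\cE_{\gamma}(t))$ on $r_{0}\leq r\leq R$.

Suppose this bound held, for some $0\leq\gamma<\gamma(R)$, on a nonmeager subset of $\cS$. The Banach--Steinhaus theorem would give
\[
  \sup_{r_{0}\leq r\leq R}|U(t)g|\lesssim\cE_{\gamma}(t)\norm{\ang{x}^{n}g}_{C^{n}}\qquad\text{for all }g\in\cS .
\]
The same duality would then give \eqref{eq:bilinear}, contradicting Proposition~\ref{prop:lower}. Letting $\gamma\uparrow\gamma(R)$ along a sequence finishes the proof.
\end{proof}

\appendix
\section{The Klein--Gordon equation, and the proof of Theorem~\ref{thm:KG}}

Let $a=0$. The function $\psi=r\Psi$ solves $(\partial_{t}^{2}+\mathcal H)\psi=0$, where $\mathcal H=-\partial_{x}^{2}+V$. On spherical harmonics of degree $l$,
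\[
  V=\frac{\Delta B^{2}}{r^{4}},\qquad
  B^{2}=\lambda^{2}+m^{2}r^{2}+\frac{2M}r-\frac{2Q^{2}}{r^{2}},\qquad\lambda^{2}=l(l+1).
\]
Put $L=l+2$. The projections and $\lambda$ do not depend on $\omega$, so all frequencies can be treated mode by mode. Negative frequencies are obtained by complex conjugation.

\subsection{Small frequencies}
Use $(u,v)=(\hat\psi,\hat\psi')$, so that $\alpha=1$ and $\beta=V-\omega^{2}$. Lemma~\ref{lem:ends}(b) holds with $\tilde\alpha=r^{2}/\Delta$. The Volterra equation for $u_{-}=e^{-i\omega x}(1+O(L^{2}\Delta))$ gives Lemma~\ref{lem:ends}(a) near $\omega=0$, apart from the bound on $\Im\mu_{-}$.

At $\omega=0$ we have $\alpha,\beta>0$ everywhere, $u_{-},v_{-}>0$, and $-\mu_{+}\asymp1$ at $x_{\infty}$. Hence $|W(X_{+},X_{-})|\asymp|X_{+}||X_{-}|$ at $x_{\infty}$, and Lemma~\ref{lem:agmon}(b) gives $|G|\approx e^{-d}$. The Neumann series in Lemma~\ref{lem:green} now proves Proposition~\ref{prop:regular} for $|\omega|\leq L^{-C_{3}}$, for some $C_{3}$.

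\subsection{The remaining frequencies}
For $\omega\geq L^{-C_{3}}$ use $(u,v)=(\hat\psi,\hat\psi'/\omega)$. We obtain \eqref{eq:sys} with source $(\hat f/\omega,0)$ and
\[
  \alpha=\omega,\qquad\beta=\frac V\omega-\omega,\qquad b=\frac V{2\omega}>0,\qquad p=\omega-b .
\]
These coefficients are semialgebraic and $\lp1$. We have $\alpha\beta=(\Delta B^{2}-P^{2})/r^{4}$ with $P=\omega r^{2}$. The proof of Lemma~\ref{lem:barrier} applies with $Z=0$, and the last claim of part (c) now holds for every mode.

Lemma~\ref{lem:ends} holds with $\tilde\alpha=\omega r^{2}/\Delta$, so that $\omega$ replaces $m+\omega$, and with $b\lp\Delta$ near the horizon. In Lemma~\ref{lem:phase}, $\mathsf D=\diag(1+V/\omega^{2},1)$ satisfies $1\leq\mathsf D\lp1$. Sections~\ref{sec:green} and~\ref{sec:upper} use nothing else about the coefficients. Thus Theorem~\ref{thm:upper} holds for $(\partial_{t}^{2}+\mathcal H)\psi=f$.

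\subsection{The lower bounds}
In Proposition~\ref{prop:lower}, replace $J$ by $1$ and $U(t)$ by $\sin(t\sqrt{\mathcal H})/\sqrt{\mathcal H}$. The norm of this operator is at most $t$, which suffices for $t\leq e^{CL}$.

Only the first component $u$ of $\be$ is now coupled to the source and observed, so we define $f_{1}$ and $g$ with $u$ in place of $\cU\be$. We have $u'=\omega v$, with $u''=O(L^{2})u$ near $x_{R}$ and $u''=O(1)u$ near $x(r_{L})$. Rescaling each support to unit length shows that $|\be|$ is constant on it up to factors $\approx1$. It also shows that the integral of $|u|^{2}$ against the cutoff is $\approx|\be|^{2}$. The rest of the proof is unchanged, and Theorem~\ref{thm:main} follows as before.

The proof of Theorem~\ref{thm:schwartz} uses the ellipticity of $\mathcal H$ and the self-adjointness of the sine and cosine propagators, in place of time reversal. For Theorem~\ref{thm:Lp} with $p<3$, replace \eqref{eq:cons} by conservation of energy. At frequency $\omega>0$ the energy flux is a positive multiple of $\omega^{2}\cF$. So for generic data, the energy in $x\geq x_{1}$ has a positive limit. Commuting with $\partial_{t}$ and rotations shows that the derivatives of $\psi$ of order at most two are bounded in $L^{2}(x\geq0)$, uniformly in $t$. By interpolation, $\norm{\psi(t)}_{L^{2}(x\geq0)}$ cannot then tend to zero. This proves Theorem~\ref{thm:KG}.\qed

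\end{document}
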